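\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\fa}{\mathfrak a}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\dpp}{\frac{\mathrm dp}{(2\pi)^3}}
\newcommand{\ii}{\mathrm i}
\newcommand{\sC}{\mathsf C}
\newcommand{\tO}{\widetilde O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}

\begin{document}

\title[The Bogoliubov field in the thermodynamic limit]{The Bogoliubov field and local counting statistics for the dilute Bose gas in the thermodynamic limit}
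\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional Bose gas with a fixed repulsive interaction of finite range, hard spheres included, at temperatures proportional to the critical one. The thermodynamic limit is taken first and the dilute limit second. Below the critical temperature we prove that, on the scale of the healing length and up to a random local phase, the fluctuations of the field converge to the Bogoliubov field, whose components are a massive and a massless Gaussian free field. We deduce Bogoliubov's momentum distribution and a central limit theorem for particle numbers with Ornstein--Zernike covariance. On the scale of the interparticle distance we prove that the Gibbs state converges locally in trace norm, and that the particle positions converge in total variation to the boson point process. This last result holds below, at and above the critical temperature. The proof turns a stability estimate for the free energy into a coupling with a Gaussian field. It uses neither a spectral gap nor long-range order.
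\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Measuring the positions of the atoms in a Bose gas produces a random point configuration. For a dilute gas in the condensed phase, physics predicts its law on two length scales. On the scale of the interparticle distance the interaction should be invisible, except that it fixes the local density of the condensate. On the much larger scale of the healing length it should suppress density fluctuations, as described by the positive temperature version of Bogoliubov theory due to Lee and Yang \cite{LY} and Popov \cite{Popov}.

In this article we prove both predictions in the thermodynamic limit. The interaction is any nonnegative radial potential of finite range, and the temperature is any fixed multiple of the critical temperature of the ideal gas. Our first main result concerns the random field obtained by measuring the Gibbs state in coherent states. In the condensed phase, this field is locally a constant of deterministic modulus and uniformly distributed phase, plus a small Gaussian fluctuation. The radial part of the fluctuation is a massive Gaussian free field and the tangential part is a massless one.

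From this we obtain the distribution of the quantum field, the momentum distribution, and a central limit theorem for the numbers of particles in regions of size up to the healing length. We also show that the microscopic statistics are those of the boson point process \cite{Macchi,TI}, whatever the potential.

The closest earlier work is that of Deuchert, Napi\'orkowski and Ruba \cite{DNR}, which builds on the trace norm approximation of Deuchert, Nam and Napi\'orkowski \cite{DNN}. They introduced the Bogoliubov field and proved limit theorems of the above kind for a mean-field gas on the unit torus. In particular, they answered for that model the question of \cite[Section~6.2.3]{Bardenet} whether an interacting system can have the local statistics of the boson point process. In their model the potential is bounded and weak, and its range, the healing length and the size of the torus are all comparable. The healing scale is then protected by the spectral gap of the Laplacian. Here the potential may be infinite, its range is the smallest length in the problem, and the torus is arbitrarily large compared with the healing length.

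For the dilute gas in the thermodynamic limit at such temperatures, previous results on the condensed phase concern mainly the free energy. Its first correction was found by Seiringer \cite{Sei} and Yin \cite{Yin}; see also \cite{BBCD}. Brooks, Oldenburg and Saint Aubin \cite{BOS} recently proved an upper bound containing the next term for integrable potentials. In the Gross--Pitaevskii limit, condensation was proved in \cite{DS}, and upper bounds containing the Bogoliubov contribution in \cite{BDS,CD}. Much lower temperatures are treated in \cite{HHNST,HHST}. The recent preprints \cite{OA1,OA2} establish, for hard spheres in the thermodynamic limit, condensation at a sufficiently low positive temperature and Bogoliubov's momentum distribution in the ground state. We do not use these results. We know of no earlier limit theorem for the field or the particle counts of the dilute gas in infinite volume at a fixed fraction of the critical temperature.

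Our proof determines the free energy with an error that is much smaller than the temperature \emph{per healing volume}, and keeps track of the nonnegative remainders. These remainders are relative entropies with respect to Gaussian measures. Talagrand's inequality \cite{Tal} converts them into couplings, with constants independent of the volume.

Several ingredients have predecessors. For the upper bound we open the hard core by a change of the pair distance. This idea comes from the physics literature \cite{EG,FNRS}; we make it applicable by first discarding clusters of three particles. For the lower bound we complete a square with the scattering solution, in the spirit of \cite{BFS,FS,BBCO}. We pass to a classical field through the monotonicity of the relative entropy, as in \cite{LNR15,LNR21}. Treating low momenta by coherent states and high momenta by relative entropy goes back to \cite{Sei}, and the use of transport inequalities to bound exponential integrals to \cite{BG}. For a related Gaussian limit in a classical spin system see \cite{NW}.

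\section{Setup and Main Results}

\subsection{Fock space and Hamiltonian}
Let $\Lambda=(\R/L\mathbb Z)^3$ and $\Lambda^*=(2\pi/L)\mathbb Z^3$. On the bosonic Fock space $\mathscr F(L^2(\Lambda))$ we use the standard operators $a_p$, $a_x$, $a(f)$, the number operator $\cN$, the second quantization $\dG$, and $\Phi(f)=a(f)+a^*(f)$. The coherent state with $a(f)\Omega_\varphi=\langle f,\varphi\rangle\Omega_\varphi$ is denoted by $\Omega_\varphi$.

Throughout, $v:\R^3\to[0,\infty]$ is measurable, radial and compactly supported, with scattering length $\fa>0$. The Hamiltonian $\cH$ acts on the $n$-particle sector as
\[
\sum_{i=1}^n-\Delta_i+\sum_{i<j}v(x_i-x_j),
\]
in the sense of quadratic forms.

\subsection{Gibbs state and dilute limit}
Let $G$ be the canonical Gibbs state of $N=\rho L^3$ particles at inverse temperature $\beta$. The critical density of the ideal gas is $\rho_c(\beta)=\int(e^{\beta p^2}-1)^{-1}\dpp$, and $\beta_c(\rho)$ is defined by $\rho_c(\beta_c)=\rho$. By the \textbf{dilute limit} we mean any sequence of parameters with $v$ fixed and
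\begin{equation}\label{eq:limit}
\rho\to0,\qquad \beta/\beta_c(\rho)\to\kappa\in(0,\infty),\qquad L\ge L_0(\rho,\beta).
\end{equation}
The threshold $L_0$ is chosen in Section~\ref{sec:conv}. There is no upper bound on $L$, so the results hold in particular when $L\to\infty$ is taken first.

From now on we measure lengths in units of $\beta^{1/2}$. Then $\beta=1$, $\rho_c$ is a constant, and $\rho\to\kappa^{3/2}\rho_c$. Moreover $\fa\to0$, and $v$ is supported in a ball of radius $C\fa$. We put $\bar\rho_0=[\kappa^{3/2}-1]_+\rho_c$. For $\kappa>1$ we also put
\[
\rho_0=\rho-\rho_c\to\bar\rho_0,\qquad \xi=(16\pi\fa\rho_0)^{-1/2}\to\infty .
\]
The length $\xi$ is the \textbf{healing length}.

\subsection{Point process and random field associated with the Gibbs state}
The point process $\Theta=\sum_j\delta_{X_j}$ is defined by sampling $(X_1,\dots,X_N)$ from the diagonal of the kernel of $G$. Thus $\Theta(f)$ has the distribution of $\dG(f)$ in the state $G$. We write $N_B=\Theta(\mathbf 1_B)$.

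Let $\lambda=\ln(1/\fa)$, let $P$ be the projection onto the momenta $|p|\le\lambda$, and let $G_<$ be the reduced state of $G$ on $\mathscr F(PL^2(\Lambda))$. The \textbf{field} $\phi$ is the random element of $PL^2(\Lambda)$ whose law is the lower symbol
\[
\dd\nu(\phi)=\langle\Omega_\phi,G_<\Omega_\phi\rangle\prod_{|p|\le\lambda}\frac{\mathrm d^2\phi_p}{\pi}.
\]
This law is invariant under translations and under multiplication by a constant phase.

\subsection{Boson point process}
For $\kappa\ge1$ let $\bar\mu=0$. For $\kappa<1$ let $\bar\mu<0$ be the chemical potential of the ideal gas of density $\kappa^{3/2}\rho_c$. Let $H$ be the centered, circularly symmetric complex Gaussian field on $\R^3$ with covariance operator $(e^{-\Delta-\bar\mu}-1)^{-1}$. The \textbf{boson point process} $\Xi$ is the Cox process with intensity $|\sqrt{\bar\rho_0}+H(x)|^2\dd x$.

Let $\vartheta$ be a uniformly distributed angle, independent of all other fields. For a cube $B\subset\R^3$ we define a state on $\mathscr F(L^2(B))$ by
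\[
G^{\rm id}_B=\E\,|\Omega_{\varphi}\rangle\langle\Omega_{\varphi}|,\qquad \varphi=\big(e^{\ii\vartheta}\sqrt{\bar\rho_0}+H\big)\big|_B .
\]
It is the restriction to $B$ of the Araki--Woods state \cite{AW}, and its point process is $\Xi|_B$. We write $G_B$ for the reduced state of $G$ on the same space.

\subsection{Bogoliubov field}
For $M\ge0$ let $\Psi_1$ and $\Psi_2$ be independent real Gaussian free fields on $\R^3$ with covariances $(-\Delta+M^2)^{-1}$ and $(-\Delta)^{-1}$. The \textbf{Bogoliubov field} is
\[
\Psi_M=2^{-1/2}(\Psi_1+\ii\Psi_2).
\]
It is the infinite volume version of the field of \cite{DNR}, for a point interaction.

A \emph{test function} is a bounded measurable function $f:\R^3\to\mathbb C$ with compact support. The variance of $2\re\langle f,\Psi_M\rangle$ is $2\sigma_M(f)$, where
\[
\sigma_M(f)=\langle\re f,(-\Delta+M^2)^{-1}\re f\rangle+\langle\im f,(-\Delta)^{-1}\im f\rangle .
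\]
We probe the gas on length scales $r$ with
\begin{equation}\label{eq:scale}
r\to\infty,\qquad r/\xi\to M\in[0,\infty),
\end{equation}
using the functions $f_r(x)=r^{-5/2}f(x/r)$ on $\Lambda$.

\subsection{Main results part I: the condensed phase}

\begin{thm}[\textbf{Convergence to the Bogoliubov field}]\label{thm:field}
Consider the dilute limit \eqref{eq:limit} with $\kappa>1$. There is a uniformly distributed angle $\theta$, which is a function of $\phi$, such that for every scale $r$ as in \eqref{eq:scale} and all test functions $f^1,\dots,f^n$,
\[
\Big(\theta,\ \big(\langle f^j_r,\,e^{-\ii\theta}\phi-\sqrt{\rho_0}\rangle\big)_{j=1}^n\Big)\xrightarrow{d}\Big(\vartheta,\ \big(\langle f^j,\Psi_M\rangle\big)_{j=1}^n\Big).
\]
\end{thm}

In other words, $\phi(x)\approx e^{\ii\theta}\big(\sqrt{\rho_0}+r^{-1/2}\Psi_M(x/r)\big)$. The remaining theorems concern physical observables and make no reference to the cutoff $P$.

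\begin{thm}[\textbf{Limiting distributions for the quantum field}]\label{thm:quantum}
Assume $\kappa>1$ and \eqref{eq:scale}, and let $f$ be a test function with $\int f=0$.
\begin{enumerate}[label=(\alph*)]
\item \textbf{Distribution of the field operator.} The distribution of $\Phi(f_r)$ in the state $G$ converges weakly to that of $2\re[e^{\ii\vartheta}\langle f,\Psi_M\rangle]$.
\item \textbf{Momentum distribution.} We have
\[
\Tr[a^*(f_r)a(f_r)G]\to\int_{\R^3}\frac{p^2+M^2/2}{p^2(p^2+M^2)}\,|\widehat f(p)|^2\dpp .
\]
\end{enumerate}
\end{thm}

\begin{thm}[\textbf{Local counting statistics}]\label{thm:count}
Consider the dilute limit \eqref{eq:limit} with $\kappa>1$.
\begin{enumerate}[label=(\alph*)]
\item \textbf{Fluctuations up to the healing length.} Assume \eqref{eq:scale} and $r/\lambda^3\to\infty$. For every real test function $f$,
\[
\Theta(f_r)-\rho\int f_r\xrightarrow{d}2\sqrt{\bar\rho_0}\,\re\langle f,\Psi_M\rangle .
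\]
In particular, for bounded Borel sets $B_1,\dots,B_n$, the vector $\big(r^{-5/2}(N_{rB_j}-\rho|rB_j|)\big)_j$ converges in distribution to a centered Gaussian vector with covariance matrix
\[
\frac{\bar\rho_0}{2\pi}\int_{B_i}\int_{B_j}\frac{e^{-M|x-y|}}{|x-y|}\dd x\dd y .
\]
\item \textbf{Microscopic statistics.} For every cube $B$ we have $\|G_B-G_B^{\rm id}\|_1\to0$. Consequently $\Theta|_B\to\Xi|_B$ in total variation.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem:main}
\begin{enumerate}[label=(\alph*)]
\item In the original units, the covariance in Theorem~\ref{thm:count}(a) is the Fourier multiplier $2\rho_0\beta^{-1}(p^2+16\pi\fa\rho_0)^{-1}$. Its value $(8\pi\fa\beta)^{-1}$ at $p=0$ is the one predicted by the compressibility. The potential enters our theorems only through $\xi$.
\item The phase $\theta$ is attached to a neighbourhood of the origin. We do not prove long-range order, nor a central limit theorem at fixed density for arbitrarily large sets. The limit law of the total number of excited particles, found in \cite{DNR} for the mean-field gas, is not addressed here.
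\item We use only that $G$ is translation invariant, commutes with $\cN$, has density $\rho$, and satisfies \eqref{eq:ensembles} below. The theorems therefore also hold for a grand canonical Gibbs state with expected particle number $N$.
\item The proof gives, in the original units and for $\kappa>1$, the Lee--Yang expansion of the free energy per volume,
\[
\mathsf f_0+4\pi\fa(2\rho^2-\rho_0^2)-\frac{16\sqrt\pi}{3\beta}(\fa\rho_0)^{3/2}(1+o(1)),
\]
where $\mathsf f_0$ is the ideal gas value. For integrable $v$ the upper bound is due to \cite{BOS}, with a better error term. What we need is the stability statement behind the lower bound, Proposition~\ref{prop:coupling}.
\end{enumerate}
\end{remark}

\subsection{Main results part II: the non-condensed phase}

\begin{thm}\label{thm:high}
The conclusions of Theorem~\ref{thm:count}(b) also hold for $\kappa\in(0,1]$. For $\kappa=1$ it does not matter how $\beta/\beta_c$ approaches $1$.
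\end{thm}

\subsection{Organization of the article}
In Section~\ref{sec:eff} we bound the free energy from above by that of a Gaussian trial state, and from below by that of a classical field theory. In Section~\ref{sec:semi} we compare the two bounds, construct the coupling, and prove Theorem~\ref{thm:field}. Theorem~\ref{thm:quantum} is proved in Section~\ref{sec:quantum}, and Theorems~\ref{thm:count} and~\ref{thm:high} in Section~\ref{sec:count}.

\section{Effective theories}\label{sec:eff}

\subsection{Conventions and known results}\label{sec:conv}
Constants $C,c>0$ may depend on $v$, $\kappa$ and the test functions, and $\fa$ is always small enough. We write $A\lesssim B$ for $A\le C\lambda^CB$, and $A=\tO(B)$ for $|A|\lesssim B$. We set
\[
g=8\pi\fa,\qquad \cK=\dG(p^2),\qquad \cF(\Gamma)=\Tr[\cH\Gamma]-S(\Gamma),\qquad D=|\Lambda|^{-1}\Tr P\asymp\lambda^3,
\]
where $S$ is the von Neumann entropy. Relative entropies are written $S(\cdot|\cdot)$, and $(F,F')=\re\langle F,F'\rangle$. We split $a_x=a_x^<+a_x^>$ according to $1=P+P^\perp$, and put $\cN_>=\dG(P^\perp)$ and $\rho_>=|\Lambda|^{-1}\Tr[\cN_>G]$.

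For $\kappa>1$ we use the parameters
\begin{equation}\label{eq:par}
m=\xi^{-1}=\sqrt{2g\rho_0},\qquad \ell=\xi^{17/20},\qquad q=\xi^{-21/20}.
\end{equation}
All errors in the free energy per volume will be $\tO(q^3)$, which is much smaller than $\xi^{-3}$. Note that $g\asymp\xi^{-2}$ and $g^2\ell\asymp q^3$.

We use the following standard facts.

\smallskip\noindent\emph{Scattering solution} \cite[Appendix~C]{LSSY}. The zero energy scattering solution $\omega$ is radial and nonnegative. It satisfies $1-\fa/|x|\le\omega\le1$, with equality on the left beyond the range of $v$. The function $t\mapsto t\omega(t)$ is convex, so its slope lies in $[0,1]$. For compactly supported Lipschitz functions $h$,
\begin{equation}\label{eq:EL}
\int\nabla\omega\cdot\nabla(\omega h)+\tfrac12v\omega^2h=0 .
\end{equation}
For bounded $v$ we have $2\Delta\omega=v\omega$ and $\int v\omega=\int(2|\nabla\omega|^2+v\omega^2)=g$. The scattering length of $\min\{v,n\}$ tends to $\fa$ as $n\to\infty$; see also \cite{BFS}.

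\smallskip\noindent\emph{Equivalence of ensembles} \cite{Rob,Ruelle}. As $L\to\infty$ with the other parameters fixed,
\begin{equation}\label{eq:ensembles}
\cF(G)\le\inf\{\cF(\Gamma):\Tr[\cN\Gamma]=N\}+o(|\Lambda|),
\end{equation}
where the infimum is over states on Fock space. We choose $L_0\ge\fa^{-10}$ so large that this error is at most $\fa^{10}|\Lambda|$. We require the same accuracy when the finitely many momentum sums in Sections~\ref{sec:trial}, \ref{sec:classical}, \ref{sec:UV} and \ref{sec:IR} are replaced by integrals.

\smallskip\noindent\emph{Entropy} \cite{OP}. The entropy is subadditive. The relative entropy does not increase under a partial trace, or under a measurement such as the passage to the lower symbol. On the Fock space of any set of momentum modes, and for $t(p)>0$,
\begin{equation}\label{eq:ideal}
\Tr[\dG(t)\Gamma]-S(\Gamma)=\sum_p\ln(1-e^{-t(p)})+S(\Gamma|\Gamma^t),
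\end{equation}
where $\Gamma^t$ is the Gibbs state of $\dG(t)$. For finitely many modes, the Berezin--Lieb inequality \cite{Berezin,Lieb} states that a mixture of coherent states with density $\varrho$ has entropy at least $-\int\varrho\ln\varrho$. Here the reference measure is $\prod\mathrm d^2\phi_p/\pi$.

\smallskip\noindent\emph{Talagrand's inequality} \cite{Tal}. Let $\gamma$ be the Gaussian measure with density proportional to $e^{-Q}$, where $Q$ is a positive definite quadratic form on a finite-dimensional real space. Any probability measure $\nu'$ admits a coupling $(X,X^*)$ with $\gamma$ such that
\begin{equation}\label{eq:Tal}
\E\,Q(X-X^*)\le S(\nu'|\gamma).
\end{equation}
The coupling can be chosen measurably in parameters, so we may apply \eqref{eq:Tal} to conditional laws.

\smallskip\noindent\emph{Lower symbol.} Anti-normal ordering gives
\begin{equation}\label{eq:antinormal}
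\begin{aligned}
\E\,e^{2\ii(f,\phi)}&=e^{-\|Pf\|^2/2}\Tr[e^{\ii\Phi(Pf)}G],\\
\E|\langle f,\phi\rangle|^2&=\Tr[a^*(Pf)a(Pf)G]+\|Pf\|^2 .
\end{aligned}
\end{equation}
Next, let $(e_j)$ be an orthonormal basis of $PL^2(\Lambda)$, and let $(n_j)$ have the joint law of the corresponding occupation numbers in $G$. Averaging the density of $\nu$ over the phases of the coefficients $\langle e_j,\phi\rangle$ leaves only the diagonal matrix elements of $G_<$. Hence there is a coupling in which
\begin{equation}\label{eq:Gamma}
\text{given $(n_j)$, the $|\langle e_j,\phi\rangle|^2$ are independent with laws $\mathrm{Gamma}(n_j+1)$.}
\end{equation}
Finally, the one-particle density matrix of $G$ is diagonal in momentum space. With $\widehat k(p)=\int_\Lambda e^{-\ii p\cdot x}k(x)\dd x$ this gives
\begin{equation}\label{eq:pdm}
\Tr[a^*(k)a(k)G]\le\rho\sup_p|\widehat k(p)|^2,\qquad \Tr[a^*(P^\perp k)a(P^\perp k)G]\le\rho_>\|k\|_1^2 .
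\end{equation}

\subsection{Upper bound: removing the short-range interaction}

\begin{prop}\label{prop:upper}
Let $\varphi'$ be a smooth, centered, stationary Gaussian field on $\Lambda$ with $\rho_+:=\E|\varphi'(0)|^2\le\rho$ and $\E|\nabla\varphi'(0)|^2\le C$. Let $\Gamma_0=\E|\Omega_{\varphi'}\rangle\langle\Omega_{\varphi'}|$. There is $z\ge0$ with $z^2=\rho-\rho_++O(\fa^2)$ such that
\[
\cF(G)\le\Tr[\cK\Gamma_0]-S(\Gamma_0)+|\Lambda|\Big(\frac g2\,\E|z+\varphi'(0)|^4+C\fa^{8/5}\Big).
\]
\end{prop}

\begin{proof}
Let $R=\fa^{2/5}$, let $z\in[0,C]$ and $\varphi=z+\varphi'$, and put $\Gamma^z=\E|\Omega_\varphi\rangle\langle\Omega_\varphi|$. This state has the same entropy and kinetic energy as $\Gamma_0$. Its $k$-particle densities are $\E\prod_j|\varphi(x_j)|^2\le C_k$.

\emph{Step 1: discarding triples.} In a configuration $X=(x_1,\dots,x_n)$ let $t_i$ be the distance from $x_i$ to its second nearest neighbour, with $t_i=\infty$ if $n\le2$. Let $n_3(X)$ count the ordered triples of distinct indices with $|x_i-x_j|,|x_i-x_k|\le3R$. Its expectation in $\Gamma^z$ is at most $CR^6|\Lambda|$.

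Put $\alpha_i=\alpha(t_i/R)$, where $\alpha$ is Lipschitz, equals $\pi/2$ on $[0,2]$, and vanishes on $[3,\infty]$. Since $|\nabla_Xt_i|^2=2$ almost everywhere, $\sum_i|\nabla_X\alpha_i|^2\le CR^{-2}n_3$. The map
\[
\Psi(X)\mapsto\Psi(X)\bigotimes_{i=1}^n\begin{pmatrix}\cos\alpha_i\\ \sin\alpha_i\end{pmatrix}
\]
is an isometry from $\mathscr F(L^2)$ into $\mathscr F(L^2\otimes\mathbb C^2)\cong\mathscr F(L^2)\otimes\mathscr F(L^2)$. It adds $\sum_i|\nabla_X\alpha_i|^2$ to the kinetic energy. Let $\Gamma_1$ and $\Gamma_2$ be the two marginals of the image of $\Gamma^z$. They describe the kept and the discarded particles. We have
\[
\Tr[\cK\Gamma_1]+\Tr[\cK\Gamma_2]\le\Tr[\cK\Gamma_0]+CR^4|\Lambda|,\qquad \Tr[\cN\Gamma_2]\le CR^6|\Lambda| .
\]
Subadditivity gives $S(\Gamma_0)\le S(\Gamma_1)+S(\Gamma_2)$. By \eqref{eq:ideal} with $t=p^2+\lambda^2$,
\[
S(\Gamma_2)\le\Tr[(\cK+\lambda^2\cN)\Gamma_2]+Ce^{-\lambda^2}|\Lambda|.
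\]
Therefore
\begin{equation}\label{eq:up1}
\Tr[\cK\Gamma_1]-S(\Gamma_1)\le\Tr[\cK\Gamma_0]-S(\Gamma_0)+CR^4|\Lambda| .
\end{equation}
The density of $\Gamma_1$ is continuous in $z$ and lies between $z^2+\rho_+-CR^6$ and $z^2+\rho_+$. We choose $z$ so that it equals $\rho$. Then $z^2=\rho-\rho_++O(\fa^2)$.

Let $\mathcal C_n$ be the set of configurations in which each particle has at most one other particle at distance $\le2R$. The state $\Gamma_1$ is a mixture of vectors whose components are Lipschitz functions vanishing outside $\mathcal C_n$.

\emph{Step 2: a map of the pair distance.} Let $\chi_0$ and $\chi_1$ be fixed smooth functions with values in $[0,1]$. We take $\chi_0=1$ on $[0,\frac12]$, $\chi_0=0$ on $[\frac9{10},\infty)$, and $\chi_1\not\equiv0$ supported in $(\frac12,\frac9{10})$. Put
\[
\omega_R=1-(1-\omega)\chi_0(|x|/R)+c_*\frac{\fa}{R}\chi_1(|x|/R).
\]
For $c_*=0$ we have $0\le\int(1-\omega_R^2)\le C\fa R^2$. We can therefore choose $c_*\in[0,C]$ such that $\int(1-\omega_R^2)=0$. Define
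\[
\mathsf s(t)^3=3\int_0^t\omega_R(t')^2t'^2\dd t',\qquad T(x)=\mathsf s(|x|)\frac{x}{|x|}.
\]
The map $T$ is the identity for $|x|\ge\frac9{10}R$. It has Jacobian $\omega_R^2$, and it maps $\{\omega_R>0\}$ bijectively onto $\R^3$ up to null sets.

For $t\le R/2$, the bounds $0\le(t\omega)'\le1$ and $\omega\le1$ give $t-\fa\le t\omega\le\mathsf s\le t$. Hence $\mathsf s'=(t\omega/\mathsf s)^2\le1$ wherever $\mathsf s>0$. For $R/2\le t\le R$ we have $\omega_R=1+O(\fa/R)$ and $\mathsf s=t+O(\fa)$. Thus
\begin{equation}\label{eq:T}
|T(x)-x|\le C\fa,\qquad \|\nabla T\|\le1+C\fa/R .
\end{equation}
Let $w=-\Delta\omega_R/\omega_R$ for $R/2\le|x|\le R$, and $w=0$ elsewhere. Define $W$ by $W\circ T=2w$. It is supported in $|x|\le R$, and
\begin{equation}\label{eq:W}
|W|\le C\fa R^{-3},\qquad \int W=-2\int_{R/2<|x|<R}\omega_R\Delta\omega_R=g+O(\fa^2/R).
\end{equation}

\emph{Step 3: the many-body isometry.} Define $\mathcal D_n$ like $\mathcal C_n$, with $R$ in place of $2R$. In a configuration of $\mathcal D_n$ the \emph{close pairs}, those at distance $\le R$, are disjoint. Let $\mathcal T$ act on $\mathcal D_n$ by applying $T$ to the relative coordinate of each close pair, keeping its center of mass fixed. This map is locally Lipschitz and has Jacobian $F^2$, where $F=\prod_{i<j}\omega_R(x_i-x_j)$.

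Both $\mathcal T$ and its pairwise inverse move each particle by $O(\fa)\ll R$. In a configuration of $\mathcal C_n$, a member of a close pair is at distance more than $2R$ from all particles except its partner. So $X$ and $\mathcal TX$ have the same close pairs whenever $\mathcal TX\in\mathcal C_n$, and $\mathcal T$ maps $\{F>0\}\cap\mathcal T^{-1}\mathcal C_n$ bijectively onto $\mathcal C_n$ up to null sets. Consequently
\[
\mathcal U\Psi=\mathbf 1_{\mathcal D_n}\,F\cdot(\Psi\circ\mathcal T)
\]
is an isometry on $L^2_{\rm sym}(\mathcal C_n)$.

Let $\Psi$ be Lipschitz and vanish outside $\mathcal C_n$. Then $\Psi\circ\mathcal T$ vanishes near $\partial\mathcal D_n$. Locally on $\mathcal D_n$, $F$ is a product over disjoint pairs, so \eqref{eq:EL} gives
\[
\langle\mathcal U\Psi,\cH\,\mathcal U\Psi\rangle=\int_{\mathcal D_n}F^2\Big(|\nabla(\Psi\circ\mathcal T)|^2+2\sum_{i<j}w(x_i-x_j)|\Psi\circ\mathcal T|^2\Big).
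\]
By a change of variables and \eqref{eq:T}, this is at most
\begin{equation}\label{eq:up2}
\int|\nabla\Psi|^2+\sum_{i<j}\int W(x_i-x_j)|\Psi|^2+\frac{C\fa}{R}\sum_{i\ne j}\int\mathbf 1(|x_i-x_j|\le R)|\nabla_i\Psi|^2 .
\end{equation}

\emph{Step 4: evaluation.} We use $\mathcal U\Gamma_1\mathcal U^*$ in \eqref{eq:ensembles}. It has density $\rho$ and entropy $S(\Gamma_1)$. It remains to evaluate the last two terms of \eqref{eq:up2} in $\Gamma_1$.

At most $n_3$ close pairs contain a particle with $\alpha_i\ne0$. Replacing $\Gamma_1$ by $\Gamma^z$ in the term with $W$ therefore costs at most $C\fa R^3|\Lambda|$. By stationarity,
\[
\E|\varphi(x)|^2|\varphi(y)|^2=\E|\varphi(0)|^4-\tfrac12\E\big(|\varphi(x)|^2-|\varphi(y)|^2\big)^2=\E|\varphi(0)|^4+O(|x-y|^2).
\]
By \eqref{eq:W} this term thus contributes $|\Lambda|\big(\frac g2\E|\varphi(0)|^4+O(\fa^2/R+\fa R^2)\big)$.

In the last term of \eqref{eq:up2}, the gradient falls either on the coherent state or on the angles $\alpha_k$. The first case contributes at most $C(\fa/R)R^3|\Lambda|$, since $\E|\nabla\varphi(x)|^2|\varphi(y)|^2\le C$. The second contributes at most $C(\fa/R)R^4|\Lambda|$, because a kept particle belongs to at most one close pair. Together with \eqref{eq:up1}, the total error per volume is $C(R^4+\fa^2/R+\fa R^2)\le C\fa^{8/5}$.
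\end{proof}

\subsection{Bogoliubov trial state}\label{sec:trial}
From here until Section~\ref{sec:high} we assume $\kappa>1$. Let
\[
\mathsf f_0=\int\ln(1-e^{-p^2})\dpp,\qquad \mathsf f_{\rm LY}=\mathsf f_0+\frac g2(2\rho^2-\rho_0^2)-\frac{m^3}{12\pi},\qquad \delta_\cF=\frac{\cF(G)}{|\Lambda|}-\mathsf f_{\rm LY}.
\]
We will use the elementary formula
\begin{equation}\label{eq:LYint}
\frac12\int_{|p|\le1/\ell}\Big[\ln\Big(1+\frac{m^2}{p^2}\Big)-\frac{m^2}{p^2}\Big]\dpp=-\frac{m^3}{12\pi}+O(m^4\ell).
\end{equation}

\begin{lem}\label{lem:upper}
We have $\delta_\cF\le Cq^3$.
\end{lem}

\begin{proof}
Take $\varphi'=2^{-1/2}(\varphi_1+\ii\varphi_2)$, where $\varphi_1,\varphi_2$ are independent real stationary Gaussian fields without zero mode. Their covariances are $n_1=(p^2+m^2)^{-1}$ and $n_2=p^{-2}$ for $0<|p|\le1/\ell$, and $n_1=n_2=(e^{p^2}-1)^{-1}$ for $|p|>1/\ell$.

On the modes $|p|>1/\ell$, $\Gamma_0$ is the ideal Gibbs state. By the Berezin--Lieb inequality, the other modes have entropy at least $\sum(1+\frac12\ln(n_1n_2))$. Since $\ln p^2=\ln(1-e^{-p^2})+O(p^2)$, we get
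\[
\frac{\Tr[\cK\Gamma_0]-S(\Gamma_0)}{|\Lambda|}\le\mathsf f_0+\frac12\int_{|p|\le1/\ell}\Big[\ln\Big(1+\frac{m^2}{p^2}\Big)-\frac{m^2}{p^2+m^2}\Big]\dpp+C\ell^{-5}.
\]
Let $\delta=\E[\varphi'(0)^2]=\frac1{2|\Lambda|}\sum_p(n_1-n_2)=O(m)$. Then $\rho_+=\rho_c+\delta+O(\ell^{-3})$, and so $z^2=\rho_0-\delta+O(\ell^{-3})$ in Proposition~\ref{prop:upper}. Wick's rule gives
\[
\E|z+\varphi'(0)|^4=2(z^2+\rho_+)^2-z^4+2z^2\delta+\delta^2=2\rho^2-\rho_0^2+4\rho_0\delta+O(\xi^{-2}).
\]
Now use $2g\rho_0\delta=m^2\delta$, \eqref{eq:LYint} and $\fa^{8/5}\le Cq^3$.
\end{proof}

\subsection{Lower bound: completing the square}
For $y\in\Lambda$, the operator $b_y=D^{-1/2}a_y^<$ annihilates a normalized mode. Let $n_y=b_y^*b_y$.

\begin{prop}\label{prop:lower}
In the sense of quadratic forms,
\begin{multline*}
\cH\ge\dG(p^2P)+\dG\big((\fa p^2+\lambda^2/3)P^\perp\big)\\
+\frac g2D^2\int_\Lambda n_y\min\{n_y-1,6\lambda^2\}\dd y-C\lambda^C\fa^2(\cN+|\Lambda|).
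\end{multline*}
\end{prop}

\begin{proof}
It suffices to treat bounded $v$, with constants independent of $\|v\|_\infty$. The general case follows by applying this to $\min\{v,n\}$, at fixed $\lambda$, and letting $n\to\infty$. Let $\mathsf g=v\omega\ge0$. Then $|\widehat{\mathsf g}|\le g$, $|\widehat{\mathsf g}(p)-g|\le Cg\fa^2p^2$, and
\begin{equation}\label{eq:scat}
\frac12\int v\omega^2+\int\frac{\widehat{\mathsf g}(p)^2}{4p^2}\dpp=\frac g2 .
\end{equation}
Put $h(n)=\min\{1,6\lambda^2/(n-1)\}$ for $n\ge2$, and $\mathsf A_y=D\,b_y^2\,h(n_y)$. Then $\|\mathsf A_y\|\le12\lambda^2D\lesssim1$. Since $0\le h\le1$,
\begin{equation}\label{eq:Amain}
2\re\big(\mathsf A_y^*a_y^<a_y^<\big)-\mathsf A_y^*\mathsf A_y=D^2n_y(n_y-1)(2h-h^2)\ge D^2n_y\min\{n_y-1,6\lambda^2\}.
\end{equation}
Let $\Psi$ be a normalized $n$-particle vector in $H^1$, and $A_y=\mathsf A_y\Psi$. Write $a_{y'}=c_{y'y}b_y+a^\perp_{y'}$, where $|c_{y'y}|\le D^{1/2}$ and $a_{y'}^\perp$ commutes with $\mathsf A_y$. As $\mathsf A_y$ lowers $n_y$, we find
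\begin{equation}\label{eq:Aaux}
\|a_y^<A_y\|\le\|\mathsf A_y\|\,\|a_y^<\Psi\|,\qquad \|a_{y'}A_y\|\le\|\mathsf A_y\|\big(2\|a_y^<\Psi\|+\|a_{y'}\Psi\|\big).
\end{equation}

We expand $\iint v(x-y)\|a_xa_y\Psi-\omega(x-y)A_y\|^2\ge0$. This shows that the potential energy of $\Psi$ is at least
\[
\re\iint\mathsf g(x-y)\langle A_y,a_xa_y\Psi\rangle\dd x\dd y-\frac12\int v\omega^2\int\|A_y\|^2\dd y .
\]
Let $\mathsf r(p)=\widehat{\mathsf g}(p)-g\mathbf 1(|p|\le\lambda)$ and $B_p=|\Lambda|^{-1/2}\int e^{-\ii p\cdot y}a_y^*A_y\dd y$. The first term equals
\begin{equation}\label{eq:three}
g\re\int\langle A_y,a_y^<a_y^<\Psi\rangle\dd y+g\re\int\langle (a_y^<)^*A_y,a_y^>\Psi\rangle\dd y+\re\sum_p\mathsf r(p)\langle B_p,a_p\Psi\rangle .
\end{equation}
By Cauchy--Schwarz and \eqref{eq:Aaux}, the middle term is at least $-\langle\Psi,\cN_>\Psi\rangle-C\lambda^C\fa^2(n+|\Lambda|)$.

For the last term, let $t(p)=\fa^2$ for $|p|\le\lambda$ and $t(p)=(1-\fa)p^2-\lambda^2/2$ for $|p|>\lambda$. For all $p$,
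\[
\frac{\mathsf r(p)^2}{4t(p)}\le\widehat J(p):=\frac{\widehat{\mathsf g}(p)^2}4\Big[\frac{1+2\fa}{p^2+1}+\frac{C\lambda^2}{(p^2+1)^2}\Big].
\]
Indeed, for $|p|\le\lambda$ the left side is $\tO(\fa^4)$ and the right side is at least $c\fa^2\lambda^{-2}$. For $|p|>\lambda$ we expand $1/t$ around $[(1-\fa)(p^2+1)]^{-1}$ and use $t\ge p^2/3$. The last term of \eqref{eq:three} is therefore at least
\[
-\langle\Psi,\dG(t)\Psi\rangle-\sum_p\widehat J(p)\|B_p\|^2 .
\]
The function $J$ is built by convolution from $\mathsf g$ and the Yukawa potential. It is nonnegative, and $J(x)\lesssim\fa^2e^{-|x|/2}$ for $|x|\ge1$. Its periodization $J_L$ thus satisfies
\[
\int_\Lambda J_L=\widehat J(0)\lesssim\fa^2,\qquad J_L(0)\le\int\frac{\widehat{\mathsf g}(p)^2}{4p^2}\dpp+C\lambda^C\fa^2 .
\]
The commutation relations give
\[
\sum_p\widehat J(p)\|B_p\|^2\le J_L(0)\int\|A_y\|^2\dd y+\iint J_L(y-y')\,\|a_{y'}A_y\|\,\|a_yA_{y'}\|\dd y\dd y'.
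\]
By \eqref{eq:Aaux} the double integral is $\tO(\fa^2n)$. By \eqref{eq:scat} the total coefficient of $-\int\|A_y\|^2$ is at most $g/2+\tO(\fa^2)$. We add the kinetic energy and conclude with \eqref{eq:Amain}.
\end{proof}

\subsection{The classical field theory}\label{sec:classical}
Let $\nu_0$ be the centered, circularly symmetric Gaussian measure on $PL^2(\Lambda)$ with covariance
\begin{equation}\label{eq:C}
\sC(p)=\frac1{1-e^{-p^2-\fa^2}},\qquad \frac1{p^2+\fa^2}\le\sC(p)\le1+\frac1{p^2}.
\end{equation}
It is the lower symbol of the Gibbs state of $\dG((p^2+\fa^2)P)$. With $t_*=\lambda^2D$ and $\mu=g(\rho_0+2\rho_c)$, define
\[
\mathcal W(t)=t^2-4Dt+2D^2-[t-t_*]_+^2,\qquad U(z)=\frac g2\mathcal W(|z|^2)-\mu(|z|^2-D).
\]
The function $\mathcal W$ is convex. As a function on $\R^2$, $U$ has a Lipschitz gradient, and $\|\nabla^2U\|_\infty\lesssim g$.

\begin{cor}\label{cor:classical}
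We have
\[
\frac{\cF(G)}{|\Lambda|}\ge\mathsf f_0+\mu\rho+\frac{S(\nu|\nu_0)}{|\Lambda|}+\E\,U(\phi(0))+\rho_>-C\lambda^C\fa^2 .
\]
\end{cor}

\begin{proof}
By \eqref{eq:Gamma}, given $n_y=n$ the variable $|\phi(y)|^2/D$ has law $\mathrm{Gamma}(n+1)$. The conditional mean of $|\phi|^4-4D|\phi|^2+2D^2$ is then $D^2n(n-1)$. Since also $\mathcal W(t)\le2t_*t+2D^2$, we obtain
\[
\E[\mathcal W(|\phi(y)|^2)\mid n_y=n]\le D^2n\min\{n-1,6\lambda^2\}.
\]
Moreover $\rho=\E|\phi(0)|^2-D+\rho_>$.

Insert this into Proposition~\ref{prop:lower}, and use $S(G)\le S(G_<)+S(G_>)$, where $G_>$ is the reduced state of the modes $|p|>\lambda$. For these modes, \eqref{eq:ideal} with $t=\fa p^2+\lambda^2/4$ costs at most $C\fa^{-3/2}e^{-\lambda^2/4}$ per volume. It leaves the term $(\lambda^2/12-\mu)\rho_>\ge\rho_>$. For the modes $|p|\le\lambda$ we use \eqref{eq:ideal} with $t=p^2+\fa^2$, and the monotonicity of the relative entropy.
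\end{proof}

\section{Semiclassical analysis and proof of Theorem~\ref{thm:field}}\label{sec:semi}

We decompose $\phi=u+\eta+\zeta$ into its parts with momenta
\[
|p|\le q,\qquad q<|p|\le1/\ell,\qquad 1/\ell<|p|\le\lambda,
\]
and write $\psi=u+\eta$. Let $\sC_\eta$ and $\sC_\zeta$ be the restrictions of $\sC$ to the last two ranges, and let $Q(y)=\langle y,\sC^{-1}y\rangle$. The three parts are independent under $\nu_0$. The chain rule gives
\[
S(\nu|\nu_0)=S_u+S_\eta+S_\zeta .
\]
Here $S_u$ is the relative entropy of $u$, and $S_\eta$ and $S_\zeta$ are the mean relative entropies of $\eta$ given $u$ and of $\zeta$ given $\psi$.

Define $\tau$ by $|\Lambda|^{-1}\Tr\sC_\zeta=D+\rho_c-\tau$. Then
\begin{equation}\label{eq:tau}
\tau=\int_{|p|\le1/\ell}\frac1{p^2}\dpp+O(\ell^{-3})\asymp\frac1\ell .
\end{equation}
We put
\[
\rho_1=\rho_0+2\tau,\qquad d(z)=|z|-\sqrt{\rho_1},\qquad e(x)=\frac{u(x)}{|u(x)|},\qquad e^{\ii\theta}=e(0).
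\]
The angle $\theta$ is uniformly distributed, because $\nu$ is invariant under constant phases. For given $u$, let $\gamma_u$ be the Gaussian measure on the modes $q<|p|\le1/\ell$ with density proportional to
\[
\exp\big(-Q(\eta)-m^2\|\re(\bar e\eta)\|_2^2\big).
\]
It gives a mass to the component of $\eta$ in the local direction of $u$. The following estimate is the core of the paper.

\begin{prop}[\textbf{Gaussian coupling}]\label{prop:coupling}
There is a translation invariant coupling of $\phi$ with fields $\eta^*$ and $\zeta^*$ that has the following properties. Given $u$, the field $\eta^*$ has law $\gamma_u$. The field $\zeta^*$ is independent of $(u,\eta,\eta^*)$, and is circularly symmetric Gaussian with covariance $\sC_\zeta$. With $Y^*=\re(\bar e\eta^*)$ we have, at every point of $\Lambda$,
\begin{equation}\label{eq:coupling}
\E|\nabla u|^2+q^2\,\E|\eta-\eta^*|^2+\ell^{-2}\,\E|\zeta-\zeta^*|^2+\xi^{-2}\,\E\big(d(\psi)-Y^*\big)^2+\rho_>\lesssim q^3 .
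\end{equation}
Moreover, $|\delta_\cF|\lesssim q^3$.
\end{prop}

To construct the coupling, we apply \eqref{eq:Tal} to the law of $\eta$ given $u$ and the measure $\gamma_u$. We then apply it to the law of $\zeta$ given $\psi$ and the Gaussian measure with covariance $\sC_\zeta$, sampling $(\zeta,\zeta^*)$ conditionally independently of $\eta^*$. Finally we translate all fields by an independent uniform vector. This preserves the stated laws and makes the coupling translation invariant. We may then write $|\Lambda|^{-1}\E\int(\cdots)$ as an expectation at a single point, which we omit from the notation. The estimate \eqref{eq:coupling} is proved in the next two subsections.

\subsection{Thermal modes}\label{sec:UV}
Let $V(z)=\min\{(|z|^2-\rho_1)^2,\ |z|^2+\rho_1\}$. Note that $V\ge c\,d^2$.

\begin{lem}\label{lem:UV}
For some $\varepsilon$ with $0\le\varepsilon\lesssim g\ell^2$,
\begin{equation}\label{eq:star}
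(1-\varepsilon)\frac g2\,\E V(\psi)+\frac{S_u+S_\eta}{|\Lambda|}+\frac{\E|\zeta-\zeta^*|^2}{4\ell^2}+\rho_>\le\frac{m^2\tau}2-\frac{m^3}{12\pi}+\delta_\cF+C\lambda^Cq^3 .
\end{equation}
\end{lem}

\begin{proof}
We first study $\overline U(z)=\E\,U(z+\zeta^*(0))$. Let $\rho'=\rho_c-\tau$. If the term $[t-t_*]_+^2$ in $\mathcal W$ is omitted, Wick's rule gives
\[
\frac g2\big(|z|^4+4\rho'|z|^2+2\rho'^2\big)-\mu(|z|^2+\rho')=\frac g2(|z|^2-\rho_1)^2+U_0,
\]
where $U_0=-\frac g2\rho_1^2+g\rho'^2-\mu\rho'$. A direct computation shows
\begin{equation}\label{eq:U0}
U_0+\mu\rho=\frac g2(2\rho^2-\rho_0^2)-\frac{m^2\tau}2-g\tau^2 .
\end{equation}
For $|z|^2\le t_*/4$ the omitted term contributes $O(e^{-c\lambda^2})$, since $\E|\zeta^*(0)|^2\le2D$. For $|z|^2\ge t_*/4$ we use Jensen's inequality and the bound $\mathcal W(t)\ge t_*t/8$, valid for $t\ge t_*/4$. They give $\overline U(z)\ge U_0+g|z|^2$. In both cases
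\[
U_+:=\overline U-U_0+\xi^{-10}\ge\frac g2V\ge0 .
\]
A nonnegative function satisfies $|\nabla U_+|^2\le2\|\nabla^2U_+\|_\infty U_+$. Hence $|\nabla\overline U|^2\lesssim gU_+$.

Let $y=\zeta-\zeta^*$ and $F=(\nabla U)(\psi+\zeta^*)$. We have $\E Q(y)\le S_\zeta$ and $\|y\|_2^2\le2\ell^2Q(y)$. Since $g\ell^2\asymp\xi^{-3/10}$, Taylor's formula and Cauchy--Schwarz give
\[
\int U(\phi)\ge\int U(\psi+\zeta^*)-\langle F,\sC_\zeta F\rangle-\tfrac12Q(y).
\]
The conditional mean of $F$ given $\psi$ is $(\nabla\overline U)(\psi)$. The Gaussian Poincar\'e inequality, applied to the components of $\sC_\zeta^{1/2}F$, yields
\[
\E[\langle F,\sC_\zeta F\rangle\mid\psi]\le2\ell^2\int|(\nabla\overline U)(\psi)|^2+\|\nabla^2U\|_\infty^2\Tr\sC_\zeta^2\lesssim g\ell^2\int U_+(\psi)+g^2\ell|\Lambda| .
\]
Therefore
\[
\E\,U(\phi)+\frac{S_\zeta}{|\Lambda|}\ge U_0+(1-\varepsilon)\frac g2\E V(\psi)+\frac{\E|y|^2}{4\ell^2}-C\lambda^Cq^3 .
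\]
Insert this and \eqref{eq:U0} into Corollary~\ref{cor:classical}.
\end{proof}

By Lemma~\ref{lem:upper}, the right side of \eqref{eq:star} is at most $Cg/\ell$. We apply \eqref{eq:Tal} once more, this time to couple $\eta$ with the Gaussian of covariance $\sC_\eta\le2q^{-2}$. This gives $\E|\eta|^2\le C/\ell+Cq^{-2}S_\eta/|\Lambda|$. We obtain the a priori bounds
\begin{equation}\label{eq:apriori}
\E\,d(\psi)^2\le\frac C\ell,\qquad \E|\eta|^2\le\frac{C}{(q\xi)^2\ell}.
\end{equation}

\subsection{Bogoliubov modes}\label{sec:IR}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Let $Y=\re(\bar e\eta)$.

\emph{Step 1: the entropy.} Fix $u$. If $\eta$ is Gaussian with covariance $\sC_\eta$, then $Y$ is a real Gaussian field with covariance operator $\frac14(\bar e\,\sC_\eta e+e\,\sC_\eta\bar e)$. The mean of $e^{-m^2\|Y\|_2^2}$ under this law is therefore $e^{-\mathcal L(u)}$, where
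\[
\mathcal L(u)=\frac12\Tr\ln\Big(1+\frac{m^2}2\big(\bar e\,\sC_\eta e+e\,\sC_\eta\bar e\big)\Big)\ge\frac12\Tr\ln(1+m^2\sC_\eta).
\]
The inequality holds because $\Tr\ln$ is concave and multiplication by $e$ is unitary. It requires no regularity of $e$; in particular, $u$ may have vortices. By \eqref{eq:C}, \eqref{eq:LYint} and \eqref{eq:tau}, and since the modes $|p|\le q$ contribute $\tO(q^3)$ to the integral of the logarithm,
\[
\frac{\mathcal L(u)}{|\Lambda|}\ge\frac{m^2\tau}2-\frac{m^3}{12\pi}-C\lambda^Cq^3 .
\]
Changing the reference measure to $\gamma_u$ gives
\[
S_\eta=\E\,S\big(\mathrm{Law}(\eta|u)\,\big|\,\gamma_u\big)-m^2\E\|Y\|_2^2+\E\mathcal L(u).
\]
By \eqref{eq:Tal}, the first term is at least $\E[Q(\eta-\eta^*)+m^2\|Y-Y^*\|_2^2]$. Inserting this into \eqref{eq:star}, we find
\begin{equation}\label{eq:star2}
\mathcal E+\frac{S_u+\E Q(\eta-\eta^*)}{|\Lambda|}+\frac{\E|\zeta-\zeta^*|^2}{4\ell^2}+\rho_>\le\delta_\cF+C\lambda^Cq^3,
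\end{equation}
where
\[
\mathcal E=\E\Big[(1-\varepsilon)\frac g2V(\psi)+m^2\big((Y^*)^2-2YY^*\big)\Big].
\]

\emph{Step 2: two pointwise inequalities.} Let $s=\lambda\ell^{-1/2}$. For $z\in\mathbb C$ and $|t|\le s$ we claim that
\begin{equation}\label{eq:point}
(1-\varepsilon)\frac g2V(z)\ge m^2\big(2t\,d(z)-t^2\big)+cg\,(d(z)-t)^2-Cg(s+\varepsilon)s^2 .
\end{equation}
Fix a large constant $C_1$. If $|d|\le C_1s$, then $\frac g2V=\frac g2d^2(2\sqrt{\rho_1}+d)^2=m^2d^2(1+O(s))$, and \eqref{eq:point} follows from $d^2=2td-t^2+(d-t)^2$. If $|d|>C_1s$, the right side is at most $(2m^2/C_1+4cg)d^2$. This is smaller than the left side if $C_1$ is large and $c$ is small.

Next, define $\mathcal R$ by $d(\psi)=d(u)+Y+\mathcal R$. Then $0\le\mathcal R\le\min\{2|\eta|,|\eta|^2/(2|u|)\}$. If $|u|\le\sqrt{\rho_1}/2$, we have $1\le Cd(u)^2\le C(d(\psi)^2+|\eta|^2)$ and $2|\eta|\le1+|\eta|^2$. So in all cases
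\begin{equation}\label{eq:R}
0\le\mathcal R\le C\big(|\eta|^2+d(\psi)^2\big).
\end{equation}

\emph{Step 3: the lower bound on $\mathcal E$.} The covariance of $\gamma_u$ is dominated by that of the free measure. Thus $\E[|\eta^*|^2\mid u]\le C/\ell$, and given $u$ the variable $Y^*$ is a centered Gaussian of variance at most $C/\ell$. Its truncation $\widetilde Y=Y^*\mathbf 1(|Y^*|\le s)$ therefore satisfies
\[
\E[\widetilde Y\mid u]=0,\qquad \E(Y^*-\widetilde Y)^2\le Ce^{-c\lambda^2}.
\]
We use \eqref{eq:point} with $z=\psi$ and $t=\widetilde Y$, and the identity
\[
2\widetilde Yd(\psi)-\widetilde Y^2+(Y^*)^2-2YY^*=2\widetilde Yd(u)+2(\widetilde Y-Y^*)Y+\big((Y^*)^2-\widetilde Y^2\big)+2\widetilde Y\mathcal R .
\]
On the right side, the first term has mean zero, the second has mean $O(e^{-c\lambda^2})$, and the third is nonnegative. By \eqref{eq:R} and \eqref{eq:apriori}, the mean of the fourth is at least $-Cs(q\xi)^{-2}\ell^{-1}$. By \eqref{eq:par},
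\[
gs(q\xi)^{-2}\ell^{-1}\lesssim\xi^{-3-7/40},\qquad gs^3\lesssim\xi^{-3-11/40},\qquad g\varepsilon s^2\lesssim g^2\ell .
\]
All three are $\tO(q^3)$, as $q^3=\xi^{-3-6/40}$. Hence
\[
\mathcal E\ge cg\,\E\big(d(\psi)-Y^*\big)^2-C\lambda^Cq^3 .
\]

Together with \eqref{eq:star2} and Lemma~\ref{lem:upper}, this gives $|\delta_\cF|\lesssim q^3$ and $S_u\lesssim q^3|\Lambda|$. As $Q(\eta-\eta^*)\ge\frac12q^2\|\eta-\eta^*\|_2^2$, it also bounds all terms in \eqref{eq:coupling} except the first. For that term, we couple $u$ by \eqref{eq:Tal} with its counterpart under $\nu_0$. The latter has mean square gradient at most $Cq^3$, and $\|\nabla y\|_2^2\le2Q(y)$ on these modes.
\end{proof}

\subsection{Convergence to the Bogoliubov field}
For a random variable $X$ write $[X]_k=(\E|X|^k)^{1/k}$. Define
\[
\Delta_\psi=\psi-e^{\ii\theta}\sqrt{\rho_0},\qquad \chi=e^{-\ii\theta}(\eta^*+\zeta^*).
\]

\begin{lem}\label{lem:local}
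For all $x$ we have $[e(x)-e(0)]_2\lesssim\ell^{-1/2}+|x|q^{3/2}$. For $|x|\le C\xi$,
\begin{gather}
[u(x)-u(0)]_2+[\eta(x)-\eta^*(x)]_2+[\zeta(x)-\zeta^*(x)]_2\lesssim q^{1/2},\label{eq:loc1}\\
[\Delta_\psi(x)]_2\lesssim\ell^{-1/2},\qquad [\Delta_\psi(x)-\eta^*(x)]_1\lesssim q^{1/2}.\label{eq:loc2}
\end{gather}
\end{lem}

\begin{proof}
Since $\ell\le\xi\le1/q$, \eqref{eq:loc1} follows from \eqref{eq:coupling}. Together with \eqref{eq:apriori}, and since $d$ is Lipschitz, it gives
\[
[\eta]_2+[d(\psi)]_2+[d(u)]_2\lesssim\ell^{-1/2}.
\]
The first claim now follows from $|u-\sqrt{\rho_1}\,e|=|d(u)|$ and the bound on $\nabla u$. Next,
\[
d(u)=(d(\psi)-Y^*)-(Y-Y^*)-\mathcal R .
\]
By \eqref{eq:coupling} and \eqref{eq:R}, $[d(u)]_1\lesssim\xi q^{3/2}+q^{1/2}+\ell^{-1}\lesssim q^{1/2}$. Both bounds in \eqref{eq:loc2} follow from
\[
\Delta_\psi(x)=\eta(x)+\big(u(x)-u(0)\big)+e^{\ii\theta}\big(d(u(0))+\sqrt{\rho_1}-\sqrt{\rho_0}\big).\qedhere
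\]
\end{proof}

Let $\Pi$ be the projection onto the modes $q<|p|\le1/\ell$. Put $\tilde e=e^{-\ii\theta}e$, and let $\mathsf p_{\tilde e}$ be the real-linear projection $y\mapsto\tilde e\re(\bar{\tilde e}y)$. Given $u$, the field $\chi$ is Gaussian on the modes $q<|p|\le\lambda$, with density proportional to $e^{-(\chi,\mathcal A_u\chi)}$, where
\[
\mathcal A_u=\sC^{-1}+m^2\,\Pi\,\mathsf p_{\tilde e}\Pi .
\]
We extend $\mathcal A_u^{-1}$ by zero to the other modes. The conditional variance of $2(F,\chi)$ is $2\Sigma_u(F)$, with $\Sigma_u(F)=(F,\mathcal A_u^{-1}F)$.

\begin{lem}\label{lem:variance}
Assume \eqref{eq:scale} and let $f$ be a test function. Then $\Sigma_u(f_r)\le C$, and $\Sigma_u(f_r)\to\sigma_M(f)$ in probability.
\end{lem}

\begin{proof}
We allow $f$ to be the sum of a test function and a Schwartz function, in which case $f_r$ is periodized. Since $\mathcal A_u\ge\sC^{-1}$ and $L/r\to\infty$, \eqref{eq:C} gives
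\[
\limsup\ \sup_u\Sigma_u(f_r)\le\langle f,(-\Delta)^{-1}f\rangle .
\]
Both $\Sigma_u^{1/2}$ and $\sigma_M^{1/2}$ are seminorms. By density we may thus assume $\widehat f\in C_c^\infty(\R^3\setminus\{0\})$. Then $f_r$ has momenta $|p|\asymp1/r$. These lie in $(q,\lambda]$, and $r^{-2}\sC(k/r)\to k^{-2}$ on the support of $\widehat f$.

If $M=0$, the claim follows from $\sC^{-1}\le\mathcal A_u\le\sC^{-1}+m^2$ and $mr\to0$.

If $M>0$, then $\Pi f_r=f_r$. Let $\mathcal A_0$ be the operator obtained by setting $\tilde e\equiv1$, and let $k=\mathcal A_0^{-1}f_r$. On the range of $\Pi$, $\mathcal A_0$ acts as $\sC^{-1}+m^2$ on real parts and as $\sC^{-1}$ on imaginary parts. Hence $(f_r,k)\to\sigma_M(f)$. Moreover, $k$ is the periodization of $r^{-1/2}k_r(\cdot/r)$, with $k_r$ in a bounded set of Schwartz functions. So $\|k\|_2\le Cr$ and $\||x|k\|_2\le Cr^2$. By the resolvent identity,
\[
|\Sigma_u(f_r)-(f_r,k)|=m^2\big|\big(\Pi\mathcal A_u^{-1}f_r,(\mathsf p_{\tilde e}-\mathsf p_1)k\big)\big|\le Cm^2q^{-1}\big\||\tilde e-1|k\big\|_2 .
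\]
Here we used $\|\Pi\mathcal A_u^{-1}f_r\|_2^2\le2q^{-2}\Sigma_u(f_r)$. By Lemma~\ref{lem:local}, the right side has expectation $\tO((q\xi)^{-1}\ell^{-1/2})$, which tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
We have $\|f_r\|_1\le Cr^{1/2}$ and $rq\le C\xi^{-1/20}$. Lemma~\ref{lem:local} therefore gives
\[
\big[\langle f_r,e^{-\ii\theta}\phi-\sqrt{\rho_0}\rangle-\langle f_r,\chi\rangle\big]_1\lesssim(rq)^{1/2},
\]
so the left side tends to zero. As $\theta$ is a function of $u$, Lemma~\ref{lem:variance} shows that for $j\in\mathbb Z$,
\[
\E\,e^{\ii j\theta+2\ii(f_r,\chi)}=\E\,e^{\ii j\theta-\Sigma_u(f_r)}\to\delta_{j,0}\,e^{-\sigma_M(f)}.
\]
Applying this to complex linear combinations of $f^1,\dots,f^n$ proves the theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:quantum}}\label{sec:quantum}

The operators $\Phi(Pk)$ and $\Phi(P^\perp k)$ commute. By \eqref{eq:antinormal} and \eqref{eq:pdm},
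\begin{equation}\label{eq:Weyl}
\Big|\Tr[e^{\ii\Phi(k)}G]-e^{\|Pk\|^2/2}\,\E\,e^{2\ii(k,\phi)}\Big|\le\Tr[\Phi(P^\perp k)^2G]^{1/2}\le2\rho_>^{1/2}\|k\|_1+\|P^\perp k\|_2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}(a)]
Take $k=tf_r$ with $t\in\R$. Then $\|k\|_2\le C/r$ and $\rho_>\|k\|_1^2\lesssim q^3\xi$, so the right side of \eqref{eq:Weyl} tends to zero. Since $\int f=0$,
\[
\langle f_r,\phi\rangle=e^{\ii\theta}\langle f_r,e^{-\ii\theta}\phi-\sqrt{\rho_0}\rangle .
\]
The claim follows from Theorem~\ref{thm:field} and L\'evy's continuity theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}(b)]
By \eqref{eq:antinormal} and \eqref{eq:pdm} it suffices to find the limit of $\E|\langle f_r,\phi\rangle|^2$. We have $\langle f_r,u\rangle=\langle f_r,u-u(0)\rangle$. Thus \eqref{eq:loc1} gives $[\langle f_r,\phi-e^{\ii\theta}\chi\rangle]_2\lesssim(rq)^{1/2}$. By Lemma~\ref{lem:variance} and bounded convergence,
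\[
\E|\langle f_r,\chi\rangle|^2=\tfrac12\E\big[\Sigma_u(f_r)+\Sigma_u(\ii f_r)\big]\to\tfrac12\big(\sigma_M(f)+\sigma_M(\ii f)\big).
\]
This is the stated integral.
\end{proof}

\section{Local counting statistics}\label{sec:count}

\subsection{Proof of Theorem~\ref{thm:count}}
Particle positions and the field $\phi$ are outcomes of incompatible measurements. The next lemma shows that their linear statistics are nevertheless close in law.

\begin{lem}\label{lem:count}
Let $k:\Lambda\to\R$ be bounded, with $D\|k\|_2^2\le1$. Then
\[
\Big|\E\,e^{\ii\Theta(k)}-\E\,e^{\ii\int k(|\phi|^2-D)}\Big|\le CD^{1/2}\|k\|_2+C\|k\|_1\big(\rho_>^{1/2}+\|k\|_\infty+D^{1/2}\|k\|_2\big).
\]
\end{lem}

\begin{proof}
Let $h=PkP$, with eigenvalues $h_j$ and eigenvectors $e_j$ in $PL^2(\Lambda)$. Then
\[
\int k(|\phi|^2-D)=\sum_jh_j\big(|\langle e_j,\phi\rangle|^2-1\big).
\]
In the coupling \eqref{eq:Gamma}, the difference between this variable and $\sum_jh_jn_j$ has second moment
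\[
\sum_jh_j^2(\E n_j+1)\le(\rho+D)\|k\|_2^2 .
\]
The variable $\sum_jh_jn_j$ has the law of $\dG(h)$ in $G$. It remains to compare $\dG(h)$ with $\dG(k)$.

We regard $G^{1/2}$ as a vector in the Hilbert--Schmidt space. For $t\in[0,1]$ put
\[
Z_1=e^{-\ii t\dG(k)}G^{1/2},\qquad Z_2=e^{\ii(1-t)\dG(h)}G^{1/2}.
\]
Since $\dG(k-h)=\int k(x)\big(a_x^*a_x^>+(a_x^>)^*a_x^<\big)\dd x$, Duhamel's formula gives
\[
\big|\Tr[(e^{\ii\dG(k)}-e^{\ii\dG(h)})G]\big|\le\sup_t\int|k(x)|\big(\|a_xZ_1\|\,\|a_x^>Z_2\|+\|a_x^>Z_1\|\,\|a_x^<Z_2\|\big)\dd x .
\]
Clearly $\|a_xZ_1\|^2=\rho$ and $\|a_x^>Z_2\|^2=\rho_>$. For the other two factors write $a_x^<=a(P\delta_x)$, where $\|P\delta_x\|_2^2=D$. For $K\in\{k,h\}$, $|t|\le1$ and $\mathsf e_p(y)=e^{\ii p\cdot y}$,
\[
\big|\langle\mathsf e_p,(e^{\ii tK}-1)P\delta_x\rangle\big|\le\|K\mathsf e_p\|_2D^{1/2}\le\|k\|_2D^{1/2}.
\]
By \eqref{eq:pdm}, conjugating $a_x^<$ with $e^{\ii t\dG(K)}$ therefore changes $a_x^<G^{1/2}$ by at most $(\rho D)^{1/2}\|k\|_2$ in norm. Conjugating $a_x$ with $e^{\ii t\dG(k)}$ multiplies it by $e^{\pm\ii tk(x)}$. It follows that
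\[
\|a_x^<Z_2\|\le2\rho^{1/2},\qquad \|a_x^>Z_1\|\le\rho_>^{1/2}+\rho^{1/2}\big(\|k\|_\infty+D^{1/2}\|k\|_2\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}(a)]
For $k=tf_r$, the bound in Lemma~\ref{lem:count} is at most $C(\lambda^3/r)^{1/2}+C(r\rho_>)^{1/2}$, which tends to zero. It therefore suffices to study
\[
X=\int f_r\,(|\phi|^2-D-\rho).
\]
By \eqref{eq:loc1} and $[\phi]_2\lesssim1$, replacing $\phi$ by $\psi+\zeta^*$ changes $X$ by $\tO((rq)^{1/2})$ in $L^1$. Recall that $\E|\zeta^*|^2=D+\rho_c-\tau$. Expanding the square gives
\begin{align*}
|\psi+\zeta^*|^2-D-\rho={}&2\sqrt{\rho_0}\re\chi\\
&+\Big(2\sqrt{\rho_0}\re\big[e^{-\ii\theta}(\Delta_\psi-\eta^*)\big]+|\Delta_\psi|^2-\tau\Big)\\
&+2\re(\overline{\Delta_\psi}\,\zeta^*)+\big(|\zeta^*|^2-\E|\zeta^*|^2\big).
\end{align*}
By \eqref{eq:loc2} and $\ell^{-1}\le q^{1/2}$, the second line contributes $\tO((rq)^{1/2})$ to $X$ in $L^1$.

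For the third line, split $\sC_\zeta=\sC_1+\sC_2$ into the parts with $|p|\le1/r$ and $|p|>1/r$. The kernels of these operators satisfy
\[
|\sC_1(x)|\le C/r,\qquad \int|\sC_2(x)|^2\dd x\le C(r+\lambda^3),
\]
and $\sC_2\le2r^2$ as an operator. Let $F=f_r\Delta_\psi$, which is independent of $\zeta^*$. The contribution of the first term in the third line has second moment
\[
2\,\E\langle F,\sC_\zeta F\rangle\le C\,\E\big[r^{-1}\|F\|_1^2+r^2\|F\|_2^2\big]\lesssim\ell^{-1}.
\]
The contribution of the second term has second moment
\[
\iint f_r(x)f_r(y)|\sC_\zeta(x-y)|^2\dd x\dd y\le Cr^{-2}\|f_r\|_1^2+C(r+\lambda^3)\|f_r\|_2^2\le\frac Cr .
\]
Thus $X-2\sqrt{\rho_0}\,(f_r,\chi)\to0$ in $L^1$, and the claim follows from Lemma~\ref{lem:variance}. The statement about sets follows by applying it to linear combinations of their indicator functions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}(b)]
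Let $f$ be a test function supported in $B$. By Lemma~\ref{lem:local},
\[
\langle f,\phi\rangle-e^{\ii\theta}\sqrt{\rho_0}\,\langle f,1\rangle-\langle f,\zeta^*\rangle\to0\quad\text{in }L^2 .
\]
Here $\zeta^*$ is independent of $\theta$, and
\[
\langle f,\sC_\zeta f\rangle\to\|f\|_2^2+\langle f,(e^{-\Delta}-1)^{-1}f\rangle .
\]
By \eqref{eq:Weyl} we obtain
\begin{equation}\label{eq:WeylLimit}
\Tr[e^{\ii\Phi(f)}G_B]\to e^{-\|f\|_2^2/2}\,\E\,e^{2\ii(f,\,e^{\ii\vartheta}\sqrt{\bar\rho_0}+H)}=\Tr[e^{\ii\Phi(f)}G_B^{\rm id}].
\end{equation}

We have $\cF(G)\le C|\Lambda|$. Together with $v\ge0$ and \eqref{eq:ideal} for $t=p^2/2+1$, this implies
\begin{equation}\label{eq:kin}
\Tr[\cK G]\le C|\Lambda| .
\end{equation}
Let $\Delta_B$ be the Neumann Laplacian on $B$. By translation invariance, $\Tr[\dG(1-\Delta_B)G_B]\le C|B|$. The operator $\dG(1-\Delta_B)$ has compact resolvent, so the states $G_B$ lie in a set that is compact in trace norm. A state on Fock space is determined by its values on the Weyl operators $e^{\ii\Phi(f)}$, for $f$ in a dense subspace. By \eqref{eq:WeylLimit}, the only limit point is therefore $G_B^{\rm id}$.

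Finally, the total variation distance between the outcomes of a measurement is bounded by the trace distance between the states. This gives the convergence of the point processes.
\end{proof}

\subsection{High-temperature phase}\label{sec:high}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Fix $\mu'<\bar\mu$. Let $\Gamma'$ be the ideal Gibbs state with chemical potential $\mu'$, and let $\rho(\mu')$ be its density. The limit of $\rho(\mu')$ as $L\to\infty$ is smaller than $\kappa^{3/2}\rho_c$, and tends to this value as $\mu'\uparrow\bar\mu$.

The state $\Gamma'$ is a Gaussian mixture of coherent states, so Proposition~\ref{prop:upper} applies and gives
\[
\cF(G)\le\Tr[\cK\Gamma']-S(\Gamma')+C\fa|\Lambda| .
\]
In particular \eqref{eq:kin} holds, and so $\rho_>\le C\lambda^{-2}\to0$. Since $v\ge0$, \eqref{eq:ideal} yields
\[
S(G|\Gamma')\le|\Lambda|\big(|\mu'|(\rho-\rho(\mu'))+C\fa\big).
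\]
On the modes $|p|\le\lambda$, the lower symbol of $\Gamma'$ is Gaussian with covariance $(1-e^{\mu'-p^2})^{-1}\le1+1/|\mu'|$. By the monotonicity of the relative entropy and \eqref{eq:Tal}, there is a translation invariant coupling of $\phi$ with a field $\phi^*$ of this law such that
\[
\limsup\,\E|\phi(0)-\phi^*(0)|^2\le(1+|\mu'|)\lim\,(\rho-\rho(\mu')).
\]
The right side tends to zero as $\mu'\uparrow\bar\mu$. Combined with \eqref{eq:Weyl}, this proves \eqref{eq:WeylLimit} with $\bar\rho_0=0$. The compactness argument in the proof of Theorem~\ref{thm:count}(b) now applies without change.
\end{proof}

\end{document}
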